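# A proof of Okounkov's conjecture on Hilbert schemes of surfaces and multiple q-zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Okounkov conjectured in 2014 that normalized generating series of tautological integrals on Hilbert schemes of points of a surface are multiple $q$-zeta values, with prescribed weight and parity. We prove this for all surfaces, equivariantly, and with Chern characters of the tangent bundle also allowed. The proof expresses the series through Euler-type infinite products whose factors are matrices.

## 1. Introduction

For $k\ge2$, let $\varphi_k(y)$ be $y^{k/2}/(1-y)^k$ if $k$ is even and $y^{(k-1)/2}(1+y)/(1-y)^k$ if $k$ is odd. Okounkov's algebra $\mathsf{qMZV}$ is spanned by $1$ and the series
$$Z(\mathbf k)=\sum_{n_1>\dots>n_r>0}\ \prod_i\varphi_{k_i}(q^{n_i}),\qquad k_i\ge2 .$$
It is filtered by the weight $|\mathbf k|=\sum k_i$.

Let $X$ be a nonsingular quasi-projective complex surface with an action of a torus $\mathbb T$ whose fixed locus is proper. Let $\mathcal M$ be an equivariant line bundle, and let $T(\mathcal M)=\chi(\mathcal M)-\chi(\mathcal I,\mathcal I\otimes\mathcal M)$ be the twisted tangent bundle of $X^{[n]}$. Put
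$$\langle f\rangle=\sum_n q^n\int_{X^{[n]}}f\cdot\mathrm{Euler}(T(\mathcal M)),\qquad \langle f\rangle'=\langle f\rangle/\langle1\rangle .$$

**Conjecture** (Okounkov [O, Conjecture 2]). *Let $f$ be a characteristic class of a tautological bundle $\mathcal L^{[n]}$, and give $\mathrm{ch}_k$ weight $k+2$. Then $\langle f\rangle'$ lies in $\mathsf{qMZV}$ and has weight at most that of $f$. If $\mathcal L=K_X^{1/2}$, it also has the parity of the weight of $f$.*

### Previous results

- Carlsson and Okounkov [CO] computed $\langle\mathrm{ch}_1\rangle'$. Carlsson [C] proved quasimodularity for $\mathbb C^2$ with the symplectic torus.
- For projective surfaces, Qin and Yu [QY] verified the conjecture modulo lower weight terms, and fully for abelian surfaces. Alhwaimel and Qin [AQ] treated $\langle\mathrm{ch}_2\rangle'$.
- The case of numerically trivial $K_X$ was settled in [Q1, Q2, WZ]. Wang and Zhou [WZ] also predicted that one still obtains multiple $q$-zeta values after inserting tangent Chern characters.
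- The strongest general result is due to Mozgovoy [M]. For projective $X$ he proved that the series lie in the larger algebra $\mathcal Z_q$ of bi-brackets, in which indices equal to $1$ are allowed.

### New results

Let $\mathcal Z\subset X^{[n]}\times X$ be the universal subscheme and $\pi$ the projection to $X^{[n]}$. For an even class $\gamma\in H^*_{\mathbb T}(X)$ and $r\ge1$, call
$$\pi_*\big(\gamma\cdot\mathrm{ch}_{j_1}(\mathcal O_{\mathcal Z})\cdots\mathrm{ch}_{j_r}(\mathcal O_{\mathcal Z})\big)$$
a *descendent of weight* $j_1+\dots+j_r$.

**Theorem 1.** *If $f$ is a product of descendents of total weight $w$, then $\langle f\rangle'$ is a linear combination, over $H^*_{\mathbb T}(\mathrm{pt})_{\rm loc}$, of the $Z(\mathbf k)$ with $|\mathbf k|\le w$ and $|\mathbf k|\equiv w \pmod 2$.*

**Corollary 2.** *Okounkov's conjecture holds. Its weight statement holds for all products of classes $\mathrm{ch}_k(V^{[n]})$, for any equivariant vector bundles $V$, and $\mathrm{ch}_k(TX^{[n]})$, each given weight $k+2$.*

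Indeed, Grothendieck–Riemann–Roch writes each of these classes as a sum of descendents of weight at most $k+2$. For $V=K_X^{1/2}$ the class $\mathrm{ch}(V)\,\mathrm{td}(X)=\hat A(X)$ is even in the Chern roots, so only weights congruent to $k$ modulo $2$ occur. Okounkov allows a connected reductive group; that case follows by restricting to a maximal torus.

Parity is meant in the spanning sense of Theorem 1. We neither use nor prove that the even and odd spans intersect trivially, which is part of [O, Conjecture 1].

Theorem 1 will follow from a statement about partitions. Put $\kappa=t_1t_2$ and
$$S_\lambda(t_1,t_2)=1-(1-t_1)(1-t_2)\sum_{(i,j)\in\lambda}t_1^{j-1}t_2^{i-1},\qquad \mathsf p_\mu(\lambda)=\prod_i S_\lambda(t_1^{\mu_i},t_2^{\mu_i}).$$
Let $\chi$ run over the $2|\lambda|$ monomials $t_1^{\mathrm{arm}+1}t_2^{-\mathrm{leg}}$ and $t_1^{-\mathrm{arm}}t_2^{\mathrm{leg}+1}$ attached to the boxes of $\lambda$. Define
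$$\mathsf w_\lambda=s^{-|\lambda|}\prod_\chi\frac{s-\chi}{1-\chi},\qquad \mathbb E_s(f)=\frac{\sum_\lambda q^{|\lambda|}\mathsf w_\lambda f(\lambda)}{\sum_\lambda q^{|\lambda|}\mathsf w_\lambda}.$$

**Theorem 3.** *Set $t_i=e^{\hbar\epsilon_i}$ and $s=e^{\hbar m}$. The coefficient of $\hbar^w$ in $\mathbb E_s(\mathsf p_\mu)$ is a linear combination of the $Z(\mathbf k)$ with $|\mathbf k|\le w$ and $|\mathbf k|\equiv w\pmod 2$.*

### Method

The starting point is an idea of Fasola, Graffeo, Lewański and Ricolfi [FGLR]. To count patterns on the boundary path of a partition, they decorate the $j$-th factor of Euler's product so that it records the path at column $j$. After division by the undecorated product, what remains are sums over $j$ of rational functions of $q^j$.

We use matrices as decorations. This handles the uniform measure $s=1$ directly (§3). For other $s$ the measure does not factor over columns, and we construct the matrix factors from a shuffle algebra (§§4–5). The decisive property is that these matrices are scalar at infinity.

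Lemma 4.1 is a variant of the shuffle description of Fock modules in [FJMM], and Lemma 5.2 is the usual mechanism behind qKZ equations [TV]. For other links between partition averages and $q$-zeta values, see [BI]. The external results we use are stated where needed; one of them is from the preprint [HMW].

## 2. Infinite products of matrices

Write $(x)_\infty=\prod_{n\ge0}(1-q^nx)$. Let $\mathbb F=\mathbb Q(t_1,t_2,c_1,c_2,\dots)$, with independent variables. A *monomial* is a Laurent monomial with coefficient $1$.

For a rational function $f$ of these and possibly other variables, let $\nu(f)$ be its order of vanishing at the point where all variables equal $1$. This is a valuation, and a difference of two distinct monomials has $\nu=1$. Setting $t_i=e^{\hbar\epsilon_i}$ and $c_j=e^{\hbar\gamma_j}$ embeds $\mathbb F$ in $\mathbb K((\hbar))$, where $\mathbb K=\mathbb Q(\epsilon_i,\gamma_j)$. On $\mathbb F$, the valuation $\nu$ is the order in $\hbar$.

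Let $\mathcal R$ be the ring of series $\sum_{w\ge0}\hbar^wf_w$ in which $f_w$ is a $\mathbb K$-combination of the $Z(\mathbf k)$ with $|\mathbf k|\le w$.

**Remark 2.1.** Membership in the span of finitely many series from $\mathbb Q[[q]]$ is defined by rational linear conditions on the coefficients. It therefore survives specialization of parameters and passes to Zariski closures.

For positive integers $l_1,\dots,l_r$ with $l_1\ge2$, and a cutoff $n_0$, put
$$\zeta^\diamond_{n_0}(\mathbf l)=\sum_{J\subset\{i:\,l_i=1\}}\ \sum_{\substack{n_0\ge n_1\ge\dots\ge n_r>0\\ n_{i-1}>n_i\text{ for }i\notin J}}\ \prod_{i\in J}\frac{q^{n_0-n_i}}{1-q^{n_0-n_i}}\prod_{i\notin J}\frac{q^{(l_i-1)n_i}}{(1-q^{n_i})^{l_i}} .$$

**Theorem** (Hirose–Maesaka–Watanabe [HMW, Theorem 1.2]). *The sum $\zeta^\diamond_{n_0}(\mathbf l)$ is a rational linear combination, with coefficients independent of $n_0$, of the sums $Z(\mathbf k)$ truncated to $n_1<n_0$, where $|\mathbf k|\le|\mathbf l|$.*

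They use the summands $y^{k-1}/(1-y)^k$ with $k\ge2$, which span the same filtered space as the $\varphi_k$. The weight bound is immediate from their recursion for the coefficients. As $n_0\to\infty$ only $J=\emptyset$ survives, and the limit is the Bradley–Zhao value $\zeta^{\rm BZ}(\mathbf l)$. Thus $\hbar^{|\mathbf l|}\zeta^{\rm BZ}(\mathbf l)\in\mathcal R$.

**Lemma 2.2.** *Let $H\in\mathbb F(y)$ have poles only at monomials, and let $H(\infty)=0$. Then*
$$H\in\hbar^{\nu(H)}\,\tfrac{\hbar}{1-y}\,\mathbb K[[\hbar,\tfrac\hbar{1-y}]].$$
*In particular $\nu(H(0))\ge\nu(H)+1$.*

*Proof.* Write $H=\sum_{i<J}h_i(1-y)^i\big/\prod_{j=1}^J(1-a_jy)$ with monomials $a_j$. Then $\nu(h_i)\ge\nu(H)+J-i$. Now use $1-a_jy=(1-y)\big(a_j+\frac{1-a_j}{1-y}\big)$. ∎

Call a square matrix $M(y)$ over $\mathbb F(y)$ *admissible* if its poles are monomials, its entries have $\nu\ge0$, and $M(\infty)=1$. Put $U=M-1$ and $U'(y)=U(y)-U(0)/(1-y)$, and define
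$$\Pi(M)=1+\sum_{r\ge1}\ \sum_{n_1>\dots>n_r>0}U'(q^{n_1})U(q^{n_2})\cdots U(q^{n_r}).$$

**Proposition 2.3.** *If $M$ is admissible, then $\Pi(M)$ and its inverse have entries in $\mathcal R$. If a row vector $T$ satisfies $TM(0)=T$, then $TM(q^n)\cdots M(q)\to T\,\Pi(M)$ $q$-adically.*

*Proof.* By Lemma 2.2, $U=\sum_{l\ge1}U_l\,y^{l-1}/(1-y)^l$ with $U_l$ divisible by $\hbar^l$. The matrix $U'$ is the part with $l\ge2$. Hence
$$\Pi(M)=1+\sum_{\mathbf l}\zeta^{\rm BZ}(\mathbf l)\,U_{l_1}\cdots U_{l_r}.$$
This has entries in $\mathcal R$ and is $1$ modulo $\hbar$, so it is invertible over $\mathcal R$. For the last claim, expand the product and use $TU=TU'$. ∎

## 3. The uniform measure

**Proposition 3.1.** $\mathbb E_1(\mathsf p_\mu)\in\mathcal R$.

*Proof.* Consider the idempotents $e=\begin{pmatrix}0&0\\1&1\end{pmatrix}$ and $e'=\begin{pmatrix}0&-1\\0&1\end{pmatrix}$. Put $\alpha=(1,0)$, $\beta=\alpha^{T}$, $A=1+(t_2-1)e$ and $B=1+(t_1-1)e'$. If $\lambda$ has $m_j$ parts equal to $j$, then
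$$S_\lambda=\alpha\,BA^{m_1}BA^{m_2}\cdots\beta .$$
To see this, expand using $\alpha e=0$, $e'\beta=0$, $ee'=0$ and $\alpha e'e\beta=-1$. Each nonconstant term selects some $B$'s followed by some $A$'s. The last selected $B$ and the first selected $A$ determine a box $(i,j)$. Summing over the other selections gives $t_1^{j-1}t_2^{i-1}$.

Taking tensor products gives the same formula for $\mathsf p_\mu(\lambda)$, with larger matrices. They satisfy $\alpha A=\alpha$ and $B\beta=\beta$. Each of $A,B$ is diagonalized by a rational matrix and has monomial eigenvalues. Hence
$$M(y)=1+(1-yB)^{-1}(A-1)\tag{1}$$
is admissible. Form the decorated Euler product, ordered from left to right,
$$\psi(z)=\prod_{j\ge1}\Big[(1-zq^j)\,B\,(1-zq^jA)^{-1}\Big]\,\beta .$$
Then $\mathbb E_1(\mathsf p_\mu)=\alpha\psi(1)$, and $(1-qzA)B^{-1}\psi(z)=(1-qz)\psi(qz)$. Writing $\psi=\sum_n(qz)^nB\sigma_n$, we obtain $\sigma_0=\beta$ and
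$$(1-q^nB)\sigma_n=(A-q^{n-1}B)\sigma_{n-1}.$$
Put $\beta_n=M(q^n)\cdots M(q)\beta$. By induction, $(1-q^nB)\sigma_n=(A-1)\beta_{n-1}$, which says that $\sigma_n=\beta_n-\beta_{n-1}$. Applying $\alpha$ also gives $q^n\alpha B\sigma_n=\alpha\sigma_n$. So $\alpha\psi(1)$ telescopes:
$$\mathbb E_1(\mathsf p_\mu)=\lim_n\alpha\beta_n=\alpha\,\Pi(M)\,\beta .\tag{2}$$
Proposition 2.3 completes the proof. ∎

## 4. Matrices from the shuffle algebra

### 4.1 The spaces

For symmetric functions $F,G$ of several variables, put
$$F*G=\sum_{I\sqcup J}F(x_I)\,G(x_J)\prod_{i\in I,\,j\in J}\omega(x_i,x_j),\qquad \omega(x,y)=\frac{(x-y/t_1)(x-y/t_2)(x-\kappa y)}{(x-y)^3}.$$
Note that $\omega\to1$ as $x/y\to0$ or $\infty$. For a function $f$ of one variable, write $[f]F=F\prod_if(x_i)$.

Fix a monomial $b$ in $t_1,t_2$ and an integer $n\ge0$. Let $\mathcal W_d=\mathcal W_d(b;c_1,\dots,c_n)$ be the space, over $\mathbb Q(t_1,t_2,c_1,\dots,c_n)$, of functions
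$$F=\frac{\mathcal N(x_1,\dots,x_d)}{\prod_{i<j}(x_i-x_j)^2\,\prod_i(x_i-b)(x_i-c_1)\cdots(x_i-c_n)},$$
where $\mathcal N$ is a symmetric polynomial and the following conditions hold.

- **(W1)** $\mathcal N$ vanishes when three variables form a *wheel*, $\{x,t_1x,\kappa x\}$ or $\{x,t_2x,\kappa x\}$.
- **(W2)** $\mathcal N(c_j,\kappa c_j,x_3,\dots)=0$ for every $j$.
- **(W3)** For every $I$, the function $F(\xi x_I,x_{I^c})$ has finite limits as $\xi\to0$ and $\xi\to\infty$.

Condition (W3) says that, for $|I|=k$, each monomial of $\mathcal N$ has degree in $x_I$ between $k(k-1)$ and $k(k-1)+2k(d-k)+(n+1)k$. These bounds pass to the specializations and limits used below. They also show that limits along nested subsets commute.

Let $\mathcal V_d\subset\mathcal W_d$ be the subspace on which the limit at $\infty$ is zero for every nonempty $I$. Put $\mathcal V_d^\circ=\{F\in\mathcal V_d:\nu(F)\ge0\}$.

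Gaussian elimination on the Taylor coefficients of numerators at $x_i=1$ gives a basis $G_i$ of $\mathcal V_d$ with $\nu(\sum a_iG_i)=\min\nu(a_i)$. This property persists when new variables are adjoined to the scalars. All matrices below refer to such a basis.

Define $\mathcal B_d$ by (W1) and (W3), allowing only the diagonal poles. By [FHHSY, §§1–2], $\mathcal B=\bigoplus\mathcal B_d$ is commutative under $*$. It is freely generated by
$$E_k=\prod_{1\le i<j\le k}\frac{(x_i-t_1x_j)(x_i-x_j/t_1)}{(x_i-x_j)^2},\qquad k\ge1 .$$
Define $P_k$ by $\sum_k E_ky^k=\exp_*\sum_k(-1)^{k-1}P_ky^k/k$, and put $Q_k=(1-t_2^k)P_k$. For a partition $\mu$, write $E_\mu,P_\mu,Q_\mu$ for the corresponding $*$-products.

For $F\in\mathcal W_d$, put $F(0)=\lim_{\xi\to0}F(\xi x)\in\mathcal B_d$. As in [N], put
$$\delta F=\sum_k\lim_{\xi\to\infty}F(x_1,\dots,x_{d-k},\xi x'_1,\dots,\xi x'_k)\in\mathcal W\otimes\mathcal B .$$
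The map $\delta$ is coassociative and respects $*$. It makes $\mathcal B$ a Hopf algebra with $\delta E_k=\sum E_i\otimes E_{k-i}$, so the $P_k$ are primitive. Finally, $\mathcal V=\{F:\delta F=F\otimes1\}$.

### 4.2 An expansion lemma

Let $z$ be a new variable. Put $\mathcal W[z]=\mathcal W(b;c_1,\dots,c_n,z)$ and
$$r_z(x)=\frac{x-\kappa z}{x-z}.$$

**Lemma 4.1.** *Every $F\in\mathcal W[z]_d$ has a unique expansion*
$$F=\sum_{|\mu|\le d}E_\mu*[r_z]G_\mu,\tag{3}$$
*where $G_\mu\in\mathcal W_{d-|\mu|}$ has coefficients rational in $z$. Moreover:*

*(a) $\nu(G_\mu)\ge\nu(F)$.*

*(b) Let $z_0\in\mathbb P^1(\overline{\mathbb F})$ be a point that is not a monomial, and put $v(F)=\min_I\operatorname{ord}_{z=z_0}F(zx_I,x_{I^c})$. Then $v(G_\mu)\ge v(F)$.*

*Proof.* Each term of (3) lies in $\mathcal W[z]$. Triple diagonal poles cancel by symmetry. Any splitting of a wheel between the two factors meets a zero of $\omega$. Condition (W2) follows from $\omega(\kappa c,c)=0$ and $r_z(\kappa z)=0$, and (W3) is clear.

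Put $y_j=t_1^jt_2z$, so that $y_1=\kappa z$. For $l\ge1$ define
$$w_j(x)=(x-y_j/t_2)(x-t_2y_{j+1}),\qquad h_l(x)=\frac{(x-y_0)(x-y_{l+1})\prod_{j=1}^{l-1}w_j(x)}{\prod_{j=1}^l(x-y_j)^2},$$
$$\partial_lF=g_l^{-1}\,[h_l^{-1}]\,F(y_1,\dots,y_l,x_1,\dots,x_{d-l}),\qquad g_l=\prod_{1\le i<j\le l}\omega(y_j,y_i)\ne0 .$$

*Step 1. We claim that*
$$\partial_l\big(E_\mu*[r_z]G\big)=\begin{cases}0&\text{if }\ell(\mu)<l,\\ E_{\mu-(1^l)}*[r_{t_2z}]G&\text{if }\ell(\mu)=l.\end{cases}\tag{4}$$
In a nonzero term of the product, $y_1$ is not in the last factor. Also $y_{j+1}$ lies in a strictly earlier factor than $y_j$, because $\omega(x,t_1x)=E_2(x,t_1x)=0$. This is impossible if $\ell(\mu)<l$.

If $\ell(\mu)=l$, it forces one $y_j$ into each factor $E_{\mu_i}$. Now
$$\omega(x,y_j)=\frac{(x-y_{j-1})w_j(x)}{(x-y_j)^3},\qquad\omega(y_j,x)=\frac{(x-y_{j+1})w_{j-1}(x)}{(x-y_j)^3}.$$
So a free variable $x$ in the same factor as $y_i$ acquires the factor
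$$\prod_{j>i}\omega(y_j,x)\cdot E_2(x,y_i)\cdot\prod_{j<i}\omega(x,y_j)=h_l(x).$$
A free variable in $G$ carries $r_z(x)\prod_j\omega(y_j,x)=h_l(x)\,r_{t_2z}(x)$. This proves (4).

*Step 2. Suppose that $F(y_1,\dots,y_{l+1},\dots)=0$. Then $\partial_lF\in\mathcal W[t_2z]$, and $(\partial_lF)(t_2y_1,\dots,t_2y_{l+1},\dots)=0$.* A condition involving more variables than are available is vacuous.

The polynomial $\mathcal N(y_1,\dots,y_l,x)$ vanishes at $x_i=y_{l+1}$ by assumption and at $x_i=z$ by (W2). By (W1) it vanishes at both roots of each $w_j$ with $1\le j<l$. These points are distinct. Hence $\partial_lF$ has the required form, with the pole $y_0=t_2z$ in place of $z$.

The old conditions are inherited. The new condition (W2) holds because $\{y_0,y_1,\kappa y_0\}$ is a wheel, and the factors we divided out do not vanish at $y_0$ or $\kappa y_0$.

Now set $x_j=\xi t_2y_j$ for $1\le j\le l+1$. By (W1), the restriction of $\mathcal N$ to these values is divisible by $\prod_{j=1}^l(x-\xi y_j)$ for every other variable $x$. After substituting $y_1,\dots,y_l$ for $l$ of those variables, it vanishes to order at least $l$ at $\xi=1$. The product $\prod_jh_l(x_j)$ vanishes there to order exactly $l-1$. This proves Step 2.

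*Step 3. Existence and uniqueness.* We show, by induction on $d$ and then on $l$, that if $F(y_1,\dots,y_{l+1},\dots)=0$, then $F$ has an expansion with all $\ell(\mu)\le l$. The case $l=d$ gives existence.

For $l=0$, the numerator is divisible by $\prod(x_i-\kappa z)$, so $F=[r_z]G$ with $G\in\mathcal W$. For $l\ge1$, Step 2 and induction give
$$\partial_lF=\sum_{\ell(\lambda)\le l}E_\lambda*[r_{t_2z}]G_\lambda .$$
By (4), $F-\sum E_{\lambda+(1^l)}*[r_z]G_\lambda$ vanishes at $y_1,\dots,y_l$, so the case $l-1$ applies to it.

For uniqueness, apply $\partial_l$ to a relation, where $l$ is the largest length that occurs, and use induction on $d$.

*Step 4. Estimates.* The construction uses four kinds of operation:

- sums;
- $*$-products with the $E_k$;
- multiplication by $g_l^{-1}$, $[h_l^{-1}]$ and $[r_z^{\pm1}]$;
- the substitutions $x_j=y_j$.

The last two also occur with $z$ replaced by $t_2^iz$. The functions $\omega,E_k,g_l,h_l,r_z$ all have $\nu=0$. They also have order $0$ at every $z_0$, including $0$ and $\infty$, whichever variables are scaled by $z$.

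A substitution cannot lower the valuation of the numerator. It leaves unchanged the valuation of each linear factor of the denominator. For (b), perform it after scaling the substituted variables by $z$; the only factors that could gain a zero are $y_j-b$ and $y_j-c_i$, and their zeros are monomials. Hence no operation lowers $\nu$ or $v$. ∎

### 4.3 The matrices

Let $\rho(x)$ be a rational function with at most simple poles, all in $\{b,c_1,\dots,c_n\}$. Assume that $\rho(\infty)=1$, $\nu(\rho)=0$, and $\rho(\kappa c_j)=0$ for all $j$. For $F$ as in (3), define
$$\mathsf m_zF=\sum_\mu G_\mu*[\rho]E_\mu\in\mathcal W_d .$$
Condition (W2) holds here because $\rho(\kappa c_j)=\omega(\kappa c_j,c_j)=0$.

**Proposition 4.2.** *The map $\mathsf m_z$ sends $\mathcal V[z]_d$ to $\mathcal V_d$ and does not lower $\nu$. Let $M_\rho(z)$ be its matrix on $\mathcal V_d\subset\mathcal V[z]_d$. Then $M_\rho$ has poles only at monomials, and $M_\rho(\infty)=\kappa^{-d}$.*

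*Proof.* Give $\mathcal B\otimes\mathcal W$ the tensor product coaction. The maps
$$Y\otimes G\mapsto Y*[r_z]G,\qquad Y\otimes G\mapsto G*[\rho]Y$$
both commute with $\delta$, since $r_z(\infty)=\rho(\infty)=1$ and $\mathcal B$ is commutative. The first is bijective by Lemma 4.1. So $\mathsf m_z$ commutes with $\delta$, and therefore sends $\mathcal V[z]$ to $\mathcal V$. The claim about $\nu$ follows from (a).

For $G\in\mathcal V_d$ independent of $z$, condition (W3) gives $v(G)\ge0$ at every $z_0$. So (b) locates the poles.

Finally take $z_0=\infty$ and $F=G-\kappa^{-d}[r_z]G$. We claim that $v(F)\ge1$. For $I=\emptyset$ this holds because $r_z(x)\to\kappa$. For $I\neq\emptyset$ it holds because $G\in\mathcal V$. By (b), $\mathsf m_zF=\mathsf m_zG-\kappa^{-d}G$ vanishes at $z=\infty$. ∎

Put $\phi(y)=(1-y)/(1-\kappa y)$ and $\Phi=\prod_{k\ge1}\phi(q^k)$. For any monomial $c$ and any $N\ge1$, Proposition 4.2 shows that
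$$M(y)=\kappa^{(1-N)d}\,\phi(y)^{-Nd}\,M_\rho(cy)\tag{5}$$
is admissible.

Suppose that functionals $T_k$ on $\mathcal V_d$ converge $q$-adically to $T_\infty$ and satisfy $T_k=\kappa^{(1-N)d}\,T_{k+1}M_\rho(q^kc)$ for $k\ge1$. Taking the limit in this recursion and applying Proposition 2.3 gives
$$T_\infty M(0)=T_\infty,\qquad T_1=\Phi^{Nd}\,T_\infty\,\Pi(M).\tag{6}$$

### 4.4 Values at zero

**Lemma 4.3.** *For $n=0$, the image of $\mathcal V_d^\circ$ under $G\mapsto G(0)$ is the set of sums $\sum_{\mu\vdash d}a_\mu Q_\mu$ with $\nu(a_\mu)\ge0$.*

*Proof.* Let $f=(b-t_2x)/(b-x)$. Since $P_k$ is primitive, $[f]P_k-t_2^kP_k$ lies in $\mathcal V_k^\circ$. Its value at zero is $Q_k$. Products of these elements give every $Q_\mu$.

Conversely, let $G\in\mathcal V_d^\circ$, and put
$$D_kG=\lim_{y\to0}G(y,t_1y,\dots,t_1^{k-1}y,x)\in\mathcal V_{d-k}.$$
Lemma 2.2, with the $x_i$ as extra parameters, gives $\nu(D_kG)\ge\nu(G)+1$. So for $\lambda\vdash d$ and $D_\lambda=\prod D_{\lambda_i}$, the scalar $D_\lambda G=D_\lambda(G(0))$ has $\nu\ge\ell(\lambda)$.

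By primitivity, a term of $D_\lambda P_\mu$ survives only if each factor $P_{\mu_j}$ has all its variables in one of the strings. Thus $D_\lambda P_\mu=0$ unless $\ell(\mu)>\ell(\lambda)$ or $\mu=\lambda$, and in all cases $\nu(D_\lambda P_\mu)\ge0$.

Moreover, $P_k$ equals $E_1^{*k}$ plus products of fewer than $k$ generators. As in Step 1, its value on a string of length $k$ is $g_k$. Hence $D_\lambda P_\lambda$ is a positive integer times $\prod g_{\lambda_i}$, and has $\nu=0$.

Downward induction on $\ell(\lambda)$ now shows that the coefficient of $P_\lambda$ in $G(0)$ has $\nu\ge\ell(\lambda)$. This is the claim. ∎

## 5. The weight bound

In this section the parameters take generic complex values with $|t_i|,|c_j|<1$, and $q$ is small. Identities between integrals are read as identities of Taylor series in $q$. The formulas obtained show that the Taylor coefficients lie in $\mathbb F$.

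Put
$$g(y)=\frac{(1-y)(1-\kappa y)}{(1-t_1y)(1-t_2y)},\qquad \Delta=\prod_{i<j}\frac{g(x_j/x_i)}{\omega(x_i,x_j)}=\kappa^{\binom d2}\prod_{i\ne j}\frac{(1-x_i/x_j)^2}{(1-t_1x_i/x_j)(1-t_2x_i/x_j)},$$
$$\tau_R(F)=\frac1{d!}\oint_{|x_i|=R}F\,\Delta\prod_{k\ge1}\prod_{i,j}g(q^kx_i/x_j)\prod_i\frac{dx_i}{2\pi\sqrt{-1}\,x_i},\qquad\tau=\tau_1 .$$
The factor $\Delta$ cancels the diagonal poles of $F$. Put $a=s/t_2$ and
$$u(x)=\frac{(ax)_\infty\,(q/ax)_\infty}{(t_1x)_\infty\,(qt_2/x)_\infty}.$$

**Lemma 5.1.** *For $\mu\vdash d$,*
$$\tau(Q_\mu)=(1-t_2)^d\,\mathbb E_1(\mathsf p_\mu),\qquad \tau([u]Q_\mu)=(1-t_2)^d\,\mathbb E_s(\mathsf p_\mu).$$

*Proof.* On symmetric functions, write $V(\alpha,\beta)=\exp(\sum\alpha_kp_k/k)\exp(\sum\beta_k\,\partial/\partial p_k)$. Let
$$\eta(x)=V\big((1-t_2^k)x^k,\ -(1-t_1^k)x^{-k}\big),\qquad W=V\Big(\frac{a^{-k}-t_2^k}{1-t_1^k},\ \frac{t_1^k-a^k}{1-t_2^k}\Big).$$
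We use two known facts about the basis of Macdonald polynomials with parameters $(t_1,1/t_2)$.

1. The map $Y\mapsto\mathcal O(Y)=\frac1{d!}\oint Y\Delta:\!\eta(x_1)\cdots\eta(x_d)\!:$ is an algebra homomorphism on $\mathcal B$. The operator $\mathcal O(E_k)$ is diagonal, with eigenvalues $(1-t_2)^ke_k(t_1^{\lambda_1},t_1^{\lambda_2}t_2,t_1^{\lambda_3}t_2^2,\dots)$. See [S] and [FHHSY, §§1, 3].
2. The diagonal entries of $W$ are the $\mathsf w_\lambda$. This is the vertex operator formula for the Ext operator [CNO, Corollary 1], with mass $\kappa/s$, written for ordinary Macdonald polynomials.

By the first fact, $\mathcal O(Q_\mu)$ has eigenvalues $(1-t_2)^d\mathsf p_\mu(\lambda)$. Now compute the traces of $q^{\deg}\mathcal O(Q_\mu)$ and $q^{\deg}W\mathcal O(Q_\mu)$ from the standard formula
$$\operatorname{Tr}q^{\deg}V(\alpha,\beta)=\frac1{(q)_\infty}\exp\sum_k\frac{\alpha_k\beta_k}{k}\frac{q^k}{1-q^k}.$$
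The terms pairing two $\eta$'s give the product of $g$'s in $\tau$. Normal ordering $W\eta(x)$ gives $(1-ax)/(1-t_1x)$. The terms pairing $W$ with $\eta(x)$ give the remaining factors of $u(x)$. Dividing by $\operatorname{Tr}q^{\deg}$ and $\operatorname{Tr}q^{\deg}W$ respectively proves the lemma. ∎

**Lemma 5.2.** *Let $\Theta$ be meromorphic on $\mathbb C^*$ and holomorphic on $R\le|x|\le R/|q|$. Suppose that $\Theta(x/q)=\Theta(x)r_z(x)\rho(x)$, and that none of $b,c_j,z$ lies on $|x|=R$. Then, for $F\in\mathcal W[z]$,*
$$\tau_R([\Theta]F)=\tau_R([\Theta r_z]\,\mathsf m_zF).$$

*Proof.* By symmetry, $\tau_R(F_1*F_2)$ is a single integral of $F_1(x)F_2(x')$. The two sets of variables interact through $\prod_{i,j}\Omega(x'_j/x_i)$, where
$$\Omega(y)=g(y)\prod_{k\ge1}g(q^ky)\,g(q^k/y).$$
This function is holomorphic on $|q|\le|y|\le1$, and $\Omega(qy)=\Omega(1/y)$. Shrink all the $x'$-contours together to radius $|q|R$. This gives
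$$\tau_R(F_1*F_2)=\tau_R\big(F_2(q\,\cdot)*F_1\big),$$
provided that $F_2$ has only diagonal poles on the way. Apply this with $F_1=[\Theta r_z]G_\mu$ and $F_2=[\Theta r_z\rho]E_\mu$, for which $F_2(q\,\cdot)=[\Theta]E_\mu$. Then sum over $\mu$. ∎

We apply Lemma 5.2 twice. The first application connects the uniform measure to an intermediate integral. The second connects that integral to $\mathbb E_s$.

### First application

Take $b=1/t_1$. Put $\Gamma_c(x)=(c/x)_\infty/(\kappa c/x)_\infty$, so that $\Gamma_c(x/q)=\Gamma_{qc}(x)=\Gamma_c(x)r_c(x)$. For $F\in\mathcal V_d(b;c_1,\dots,c_n)$, define
$$I_n(F)=\hbar^{-d}\,\Phi^{-nd}\,\tau([\Gamma_{c_1}\cdots\Gamma_{c_n}]F).$$

**Proposition 5.3.** $I_n(\mathcal V_d^\circ)\subset\mathcal R$.

*Proof.* For $n=0$, shrinking the contours gives $\tau(F)=\tau(F(0))$, since $|b|>1$. The claim then follows from Lemma 4.3, Lemma 5.1 and Proposition 3.1.

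For $n\ge1$, take $\rho=r_{c_1}\cdots r_{c_{n-1}}$. On $\mathcal V_d(b;c_1,\dots,c_{n-1})$ put
$$T_k(G)=\tau([\Gamma_{c_1}\cdots\Gamma_{c_{n-1}}\Gamma_{q^kc_n}]G).$$
Apply Lemma 5.2 with $R=1$ and $z=q^kc_n$. For $k=0$ it gives $\tau([\Gamma_{c_1}\cdots\Gamma_{c_n}]F)=T_1(\mathsf m_{c_n}F)$. For $k\ge1$ it gives $T_k=T_{k+1}M_\rho(q^kc_n)$. As $k\to\infty$, the last $\Gamma$ tends to $1$. So (6), with $N=1$, gives
$$I_{n-1}M(0)=I_{n-1},\qquad I_n=I_{n-1}\,\Pi(M)\,\mathsf m_{c_n}.\tag{7}$$
Propositions 2.3 and 4.2 complete the induction. ∎

Fix $N\ge2$. For $G\in\mathcal V_d^\circ(1/t_1)$ it follows that
$$J(G):=I_N([r_{c_1}\cdots r_{c_N}]G)=\hbar^{-d}\Phi^{-Nd}\,\tau([\Gamma_{qc_1}\cdots\Gamma_{qc_N}]G)\in\mathcal R .$$
Each $q$-coefficient of the last integral is a polynomial in the $c_j$. By Remark 2.1 we may specialize $c_j=t_2\kappa^{-j}$. For $s=\kappa^N$, the product of the $\Gamma$'s then telescopes to $(q/ax)_\infty/(qt_2/x)_\infty$.

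### Second application

Let $s=\kappa^N$, so that $|a|<1$ and $t_1/a=\kappa^{1-N}$. Take $b=1/a$, $n=0$, and
$$\rho(x)=\frac{x-1/t_1}{x-1/a},\qquad \Theta_k(x)=u(q^{1-k}x)\,\frac{(qt_1x)_\infty}{(qax)_\infty}\quad(k\ge1).$$
The function $\Theta_k$ is holomorphic on $|q|^k\le|x|\le|q|^{k-1}$. For $G\in\mathcal V_d(1/a)$, let $T_k(G)=\tau_R([\Theta_k]G)$, with any $R$ in this range.

Direct calculation gives $u(x/q)=(a/t_1)\,r_{q/t_1}(x)\,u(x)$. Hence, for $z=q^k/t_1$,
$$\Theta_k(x/q)=\Theta_k(x)\,r_z(x)\,\rho(x),\qquad \Theta_kr_z=\kappa^{1-N}\Theta_{k+1}.$$
Lemma 5.2 with $R=|q|^k$ gives $T_k=\kappa^{(1-N)d}\,T_{k+1}M_\rho(q^k/t_1)$.

We can identify both ends of this recursion. Replacing $x$ by $q^{k-1}x$ shows that $T_k(G)$ is a power series in $q$ and converges to
$$T_\infty(G)=\tau([u]\,G(0)).$$
At the other end, put $f=(1-ax)/(1-t_1x)$. Then $\Theta_1=f\cdot(q/ax)_\infty/(qt_2/x)_\infty$, and $[f]$ maps $\mathcal V_d^\circ(1/a)$ to $\mathcal V_d^\circ(1/t_1)$. So $T_1(G)=\hbar^d\Phi^{Nd}J([f]G)$.

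The powers of $\Phi$ now cancel in (6), leaving
$$J\circ[f]=\hbar^{-d}\,T_\infty\,\Pi(M).\tag{8}$$
Since $\Pi(M)$ is invertible over $\mathcal R$, we get $\hbar^{-d}T_\infty(\mathcal V_d^\circ)\subset\mathcal R$. By Lemma 4.3 we may choose $G$ with $G(0)=Q_\mu$. Lemma 5.1 then gives
$$\mathbb E_{\kappa^N}(\mathsf p_\mu)\in\mathcal R\qquad(N\ge2).$$

## 6. Parity

Let a bar denote inversion of every variable except $q$. On $\mathbb K((\hbar))$ it is $\hbar\mapsto-\hbar$. Write $f\sim f'$ if there are $a_{w,\mathbf k}\in\mathbb K$ with
$$f=\sum_{|\mathbf k|\le w}a_{w,\mathbf k}\,\hbar^wZ(\mathbf k),\qquad f'=\sum_{|\mathbf k|\le w}(-1)^{w-|\mathbf k|}a_{w,\mathbf k}\,\hbar^wZ(\mathbf k).$$
Since $\varphi_k(1/y)=(-1)^k\varphi_k(y)$, the usual expansion of a product of two nested sums preserves parity. So $\sim$ respects sums, products, and inverses of matrices congruent to $1$ modulo $\hbar$. Also $h\sim\bar h$ for $h\in\mathbb K[[\hbar]]$.

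If $f\sim f$, averaging the two expressions removes all terms of the wrong parity. Our aim is therefore to prove $\mathbb E_{\kappa^N}(\mathsf p_\mu)\sim\mathbb E_{\kappa^N}(\mathsf p_\mu)$.

**Lemma 6.1.** *For admissible $M$, put $M^\dagger=\overline{M(y)M(0)^{-1}}$, where the bar also inverts $y$. Then $\Pi(M)\sim\Pi(M^\dagger)$.*

*Proof.* Put $K_j=\big(1-U(0)\frac{q^{n_0-j}}{1-q^{n_0-j}}\big)^{-1}$. By the definition of $\zeta^\diamond$,
$$\sum_{\mathbf l}\zeta^\diamond_{n_0}(\mathbf l)\,U_{l_1}\cdots U_{l_r}=\sum_{n<n_0}U'(q^n)K_n\cdot M(q^{n-1})K_{n-1}\cdots M(q)K_1 .$$
Use [HMW] to write the left side in terms of truncated $Z(\mathbf k)$. Letting $n_0\to\infty$ gives an expression for $\Pi(M)-1$.

For fixed $n_0$ and each power of $\hbar$, the identity is one of rational functions of $q$. Replace $q$ by $1/q$, and then let $n_0\to\infty$ $q$-adically. Each $Z(\mathbf k)$ acquires the sign $(-1)^{|\mathbf k|}$, and each $K_j$ tends to $M(0)^{-1}$.

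The matrix $U'$ attached to $M(1/y)M(0)^{-1}$ is $U'(1/y)M(0)^{-1}$. So the right side tends to $\Pi\big(M(1/y)M(0)^{-1}\big)-1$. Finally replace $\hbar$ by $-\hbar$. ∎

For the matrix (1) we have $\bar A=A^{-1}$ and $\bar B=B^{-1}$, which gives $M^\dagger=M$. Hence, by (2),
$$\mathbb E_1(\mathsf p_\mu)\sim\mathbb E_1(\mathsf p_\mu).\tag{9}$$

We now carry (9) through §5. The bar preserves $\mathcal W$, the product $*$, and each $E_k$. It exchanges the limits at $0$ and $\infty$. It satisfies $\bar r_z=r_z/\kappa$, and it multiplies each $\rho$ used in §5 by a scalar.

The space $\mathcal W$ is a Hopf module over $\mathcal B$ for both actions $Y*F$ and $F*[\rho]Y$. The fundamental theorem of Hopf modules [Sw, Theorem 4.1.1] says that a Hopf module is free on its coinvariants. Writing $\mathcal B_+=\bigoplus_{d>0}\mathcal B_d$, we get
$$\mathcal W=\mathcal V\oplus(\mathcal B_+*\mathcal W)=\mathcal V\oplus(\mathcal W*[\rho]\mathcal B_+).$$
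For $F\in\mathcal V$, let $F^{\mathsf L}$ and $F^{\mathsf R}$ be the components of $\bar F$ in $\mathcal V$ for these two decompositions. Both complements are stable under the bar, so both maps are semilinear involutions. Let $\mathsf L,\mathsf R$ be their matrices.

**Lemma 6.2.** *For $F\in\mathcal V[z]_d$ we have $\mathsf m_z(F^{\mathsf L})=\kappa^{-d}(\mathsf m_zF)^{\mathsf R}$. For $M$ as in (5),*
$$\mathsf R=\kappa^{(N-1)d}M(0)\,\mathsf L,\qquad M^\dagger=\mathsf R^{-1}M\,\mathsf R .$$

*Proof.* In (3), $G_\emptyset$ is determined by $F\equiv[r_z]G_\emptyset$ modulo $\mathcal B_+*\mathcal W[z]$. Also $\mathsf m_zF\equiv G_\emptyset$ modulo $\mathcal W*[\rho]\mathcal B_+$. Since $F^{\mathsf L}\equiv\bar F\equiv\kappa^{-d}[r_z]\bar G_\emptyset$, the first formula follows.

In matrices it reads $M_\rho\mathsf L=\kappa^{-d}\,\mathsf R\,\overline{M_\rho}$. Using $\bar\phi=\kappa\phi$, we get $\mathsf R\,\overline M=\kappa^{(N-1)d}M\mathsf L$. Setting $y=0$ gives the second formula. Setting $y=\infty$ gives $\mathsf R\,\overline{M(0)}=\kappa^{(N-1)d}\mathsf L$, and the third formula follows. ∎

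Say that a functional $T$ has *type* $\mathsf L(\theta)$ if $T(F)\sim\theta^d\,T(F^{\mathsf L})$ for all $F\in\mathcal V_d^\circ$. Define type $\mathsf R(\theta)$ in the same way. We have three rules.

1. If $TM(0)=T$, then $T$ has type $\mathsf L(\theta)$ if and only if it has type $\mathsf R(\kappa^{1-N}\theta)$. This holds if and only if $T\,\Pi(M)$ has type $\mathsf R(\kappa^{1-N}\theta)$.
2. If $T$ has type $\mathsf R(\theta)$, then $T\,\mathsf m_z$ has type $\mathsf L(\kappa\theta)$.
3. Let $h$ be $r_{c_1}\cdots r_{c_N}$ or $f$, and write $\bar h=\varepsilon h$. If $T$ has type $\mathsf R(\theta)$ relative to $h\rho/h(\infty)$, then $T\circ[h]$ has type $\mathsf R(\varepsilon\theta)$ relative to $\rho$.

The first two follow from Lemmas 6.1 and 6.2. The third holds because $[h]$ maps one decomposition into the other, so that $([h]G)^{\mathsf R}=\varepsilon^d[h]G^{\mathsf R}$.

Next we interpret type $\mathsf L(1)$ when $n=0$. The projection onto $\mathcal V$ along $\mathcal B_+*\mathcal W$ is $F\mapsto\sum\mathsf S(F_{(2)})*F_{(1)}$, where $\delta F=\sum F_{(1)}\otimes F_{(2)}$ and $\mathsf S$ is the antipode. For $G\in\mathcal V$, the function $\bar G$ vanishes when any nonempty set of variables tends to $0$. Hence $G^{\mathsf L}(0)=\mathsf S\big(\overline{G(0)}\big)$.

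Now $\mathsf S(\bar Q_\mu)=t_2^{-d}Q_\mu$, and the bar also multiplies $\hbar^{-d}(1-t_2)^d$ by $t_2^{-d}$. By Lemmas 4.3 and 5.1, statement (9) therefore says that $I_0$ has type $\mathsf L(1)$. In the same way, our aim says that $\hbar^{-d}T_\infty$ in (8) has type $\mathsf L(1)$.

By (7) and rules 1 and 2, applied with $N=1$, each $I_n$ has types $\mathsf L(\kappa^n)$ and $\mathsf R(\kappa^n)$. Rule 3, with $\varepsilon=\kappa^{-N}$, shows that $J$ has type $\mathsf R(1)$. This survives the specialization of the $c_j$, by Remark 2.1 applied to pairs of series. Rule 3, with $\varepsilon=t_1/a$, shows that $J\circ[f]$ has type $\mathsf R(\kappa^{1-N})$. By (8) and rule 1, $\hbar^{-d}T_\infty$ has type $\mathsf L(1)$, as required.

**Proof of Theorem 3.** We have proved the theorem for $m=N(\epsilon_1+\epsilon_2)$, for every $N\ge2$. The coefficient of $\hbar^wq^n$ in $\mathbb E_s(\mathsf p_\mu)$ is a polynomial in $m$. Remark 2.1 gives the theorem for all $m$. ∎

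## 7. Proof of Theorem 1

**The plane.** Let $X=\mathbb C^2$, with coordinate functions of weights $\epsilon_1,\epsilon_2$, and let $m=c_1(\mathcal M)$. In the localization formula, the fixed point $\lambda$ has weight $\lim_{\hbar\to0}\mathsf w_\lambda$, and $\pi_*$ is division by $\epsilon_1\epsilon_2$.

Let $\chi_j(\lambda)$ be the restriction of $\mathrm{ch}_j(\mathcal O_{\mathcal Z})$ to this point. Then
$$1-\mathsf p_{(n)}=\sum_{j\ge1}(n\hbar)^j\chi_j .$$
By the Vandermonde determinant, some rational combination of these functions for $n=1,\dots,j$ equals $\hbar^j\chi_j+O(\hbar^{j+1})$. Multiply such combinations and take the coefficient of $\hbar^w$ in Theorem 3. This proves Theorem 1 for $\mathbb C^2$.

**Disjoint unions of planes.** Here the partition function factors over the components, and each descendent is a sum over the components. Weight and parity are additive under products, so the theorem holds in this case too.

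**General surfaces.** Let $\gamma_1,\dots,\gamma_p$ be the classes appearing in the factors of $f$. We use the universality argument of Ellingsrud, Göttsche and Lehn [EGL, §§2–4]. It shows that each coefficient of $\langle f\rangle'$ is a polynomial, independent of $X$, $\mathcal M$ and the $\gamma_i$, in the numbers
$$\int_X c_1(X)^{i}\,c_2(X)^{j}\,c_1(\mathcal M)^{k}\prod_{h\in I}\gamma_h,\qquad I\subset\{1,\dots,p\}.\tag{10}$$

Their argument applies in the present setting for the following reasons. By Grothendieck–Riemann–Roch, the whole integrand is a polynomial in descendents. The induction uses only:

- the proper maps from $X^{[n,n+1]}=\mathbb P(\mathcal I)$ to $X^{[n+1]}$ and to $X^{[n]}\times X$;
- the exact sequence comparing the two universal subschemes;
- the formula for pushing forward powers of $c_1(\mathcal O(1))$.

All three are equivariant, and proper pushforward is compatible with integrals defined by localization.

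On a disjoint union of $r$ planes, take independent weights on the components, and take the $\gamma_h$ to be arbitrary constants on each component. Each number (10) is then a sum over components of a Laurent monomial in $c_1(X),c_2(X),m,\gamma_h$. Distinct numbers correspond to distinct monomials.

The constant monomial gives $\int c_2=r$. By the Jacobian criterion, any finite set of the other sums is algebraically independent once $r$ is large. Since $r$ can be any large integer, a polynomial in the numbers (10) that vanishes on all these examples is zero.

By Remark 2.1, the conclusion of Theorem 1 amounts to the vanishing of a family of such polynomials. They vanish on disjoint unions of planes, so they vanish identically. ∎
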